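# Graph manifold groups up to measure equivalence and commensurability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify fundamental groups of graph manifolds up to measure equivalence, and graph manifolds up to commensurability. In both cases the criterion is the solvability of an explicit finite linear system, and is decidable. Closed graph manifold groups, which form one quasi-isometry class, fall into infinitely many measure equivalence classes. Two right-angled Artin groups defined by trees of diameter at least 3 are measure equivalent if and only if they are commensurable.

## 1. Introduction

A *coupling* of countable groups $G,H$ is a nonzero standard $\sigma$-finite measure space $\Omega$ with commuting measure-preserving actions of $G$ and $H$, each having a fundamental domain of finite measure. The groups are *measure equivalent* if a coupling exists. When a group $Q$ acts on a set $S$ with a fundamental domain, $|S|_Q$ denotes the measure of that domain.

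Our 3-manifolds are compact, connected and oriented, with empty or toral boundary. Two of them are *commensurable* if they have homeomorphic finite covers. A *graph manifold* is an irreducible 3-manifold whose JSJ pieces are all Seifert fibred, and which is neither Seifert fibred nor covered by a torus bundle. See [AFW] for standard facts.

### Previous results

Behrstock and Neumann [BN] classified graph manifold groups up to quasi-isometry. The closed ones are all quasi-isometric. So are the right-angled Artin groups (RAAGs) defined by trees of diameter at least 3, which are groups of graph manifolds with boundary.

*Measure equivalence.* All $\ell^2$-Betti numbers of graph manifold groups vanish [LL], so Gaboriau's invariants [Ga1] do not separate them. We know of no earlier result showing that two such groups are not measure equivalent. Horbez and Huang [HH] classified RAAGs with finite outer automorphism group, and Escalier and Horbez [EH] treated many graph products. Horbez, Huang and Ioana [HHI] proved orbit equivalence rigidity for those actions of one-ended centreless RAAGs in which every generator is ergodic. They note that the classification of the tree RAAGs themselves is open. Measurable *embeddings* between square-free RAAGs were recently characterised in [AGH], where their measure equivalence classification is again listed as open.

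*Commensurability.* Covering invariants of graph manifolds were developed in [LW, WW, YW]. Neumann [N1] classified special families, such as manifolds made of two pieces glued along a torus. Casals-Ruiz, Kazachkov and Zakharov classified the RAAGs of trees of diameter 4 [CKZ1] and of paths [CKZ2]. For arbitrary trees they found a linear system whose solvability is necessary for commensurability, and asked whether it is sufficient [CKZ2, Question 1.3].

### The invariants

Call a graph manifold $M$ *regular* if each piece fibres over an orientable orbifold of negative Euler characteristic. Every graph manifold has a regular finite cover (see §3). Both classification problems are insensitive to finite covers, so it suffices to treat regular manifolds.

Let $V$ be the vertex set of the dual graph of the JSJ decomposition. For $v\in V$, let $M_v$ be the piece, $z_v$ its oriented regular fibre, and $\chi_v>0$ minus the Euler characteristic of its base orbifold. An oriented edge $e:v\to w$ determines a boundary torus of $M_v$. Let $s_e$ be the fibre $z_w$ seen on this torus, and let $p_e=z_v\cdot s_e$ be the intersection number for the boundary orientation. Then $p_e=p_{\bar e}\ne0$. Define a symmetric matrix $A=A(M)$ by
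$$A_{vw}=\frac1{\chi_v\chi_w}\sum_{e:v\to w}\frac1{|p_e|}.$$
A loop contributes twice to $A_{vv}$.

If $M_v$ misses $\partial M$, its *charge* $k_v\in\mathbb Q$ is defined by
$$\sum_{e\text{ from }v}s_e/p_e=k_vz_v\quad\text{in }H_1(M_v;\mathbb Q),$$
and we put $\kappa_v=k_v/\chi_v^2$. If $M_v$ meets $\partial M$, we put $\kappa_v=\infty$. These data do not depend on the orientations of the fibres. Reversing the orientation of $M$ negates the finite $\kappa_v$.

A *weighted graph* is a symmetric nonnegative real matrix without zero rows, indexed by a finite nonempty set. It is *connected* if its positive entries define a connected graph. A *marking* is a function from the index set to $\mathbb R\cup\{\infty\}$.

**Definition.** Let $C$ and $A$ be weighted graphs on $W$ and $V$. A *covering* $C\to A$ is a map $\pi:W\to V$ with weights $d_x>0$, $x\in W$, such that
$$\sum_{y\in\pi^{-1}(w)}C_{xy}d_y=A_{\pi(x)w}\qquad(x\in W,\ w\in V).\tag{1}$$
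If both are marked, the covering is *marked* when $\kappa_x=\kappa_{\pi(x)}/d_x$ for all $x$, with $\infty/d=\infty$.

By linear programming duality we may define
$$\operatorname{vol}A=\max\Big\{\sum_v q_v: q\ge0,\ Aq\le\mathbf 1\Big\}=\min\Big\{\sum_v q_v:q\ge0,\ Aq\ge\mathbf 1\Big\}\in(0,\infty).$$

### New results

**Theorem A.** *Let $M,N$ be regular graph manifolds. Then $G=\pi_1M$ and $H=\pi_1N$ are measure equivalent if and only if $A(M)$ and $A(N)$ have a common covering. Every coupling $\Omega$ of $G$ and $H$ satisfies*
$$\frac{|\Omega|_G}{|\Omega|_H}=\frac{\operatorname{vol}A(M)}{\operatorname{vol}A(N)}.$$

**Theorem B.** *Regular graph manifolds $M,N$ are commensurable if and only if, for one of the two orientations of $N$, their marked weighted graphs have a common marked covering.*

Both criteria can be decided in polynomial time from the matrices and markings (Proposition 2.3).

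**Theorem C.** *A 3-manifold whose fundamental group is measure equivalent to a graph manifold group is a graph manifold.*

**Corollary D.**

1. *Two RAAGs defined by finite trees of diameter at least 3 are measure equivalent if and only if they are abstractly commensurable. This is decidable in polynomial time.*
2. *Closed graph manifold groups fall into infinitely many measure equivalence classes.*
3. *The orbit relation of every free ergodic probability-preserving action of a graph manifold group has trivial fundamental group.*

We do not classify manifolds with hyperbolic pieces among themselves.

### Method

We use the key idea of [HHI]. One recognises the subgroups $\mathbb Z\times F$ and their centres in a coupling, and divides by the centres as in Monod–Shalom [MS]. The information lost along one centre is recovered from an adjacent subgroup, because each of two commuting centres survives in the quotient by the other.

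In [HHI] this comparison untwists a cocycle, under ergodicity hypotheses. We apply it to covolumes, where no hypothesis on the coupling is needed (§6). It produces a linear system which, for trees, is that of [CKZ2] up to rescaling the unknowns. We show that every solution can be realised (§§2–4). In particular, the question of [CKZ2] has a positive answer.

## 2. Coverings of weighted graphs

Let $C\to A$ be a covering with $A$ connected, and put $D_v=\sum_{x\in\pi^{-1}(v)}d_x$. Multiply (1) by $d_x$ and sum over $x\in\pi^{-1}(v)$. The symmetry of $C$ gives $A_{vw}D_v=A_{vw}D_w$. So $D_v$ is a positive constant, the *degree* of the covering.

**Lemma 2.1.** *An orientation-preserving cover $\tilde M\to M$ of degree $n$ between regular graph manifolds induces a marked covering $A(\tilde M)\to A(M)$ of degree $n$.*

*Proof* (compare [LW, N1]). The JSJ decomposition lifts. Suppose the piece $x$ covers $v$ with degree $d_x$, and with degree $f_x$ on regular fibres. Suppose the torus $\tilde e:x\to y$ covers $e:v\to w$ with degree $d_{\tilde e}$. Then
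$$\chi_x=d_x\chi_v/f_x,\qquad p_{\tilde e}=p_ef_xf_y/d_{\tilde e}.$$
Hence
$$\frac{d_y}{|p_{\tilde e}|\chi_x\chi_y}=\frac{d_{\tilde e}}{d_x}\cdot\frac1{|p_e|\chi_v\chi_w}.$$
The degrees $d_{\tilde e}$ of the lifts of $e$ at $x$ sum to $d_x$, so (1) follows.

The piece $x$ meets the boundary exactly when $v$ does. If it does not, pushing the equation defining $k_x$ into $M_v$ gives $(d_x/f_x)k_v=f_xk_x$. Thus $\kappa_x=\kappa_v/d_x$. ∎

**Lemma 2.2.** *Having a common covering is an equivalence relation on connected weighted graphs, and likewise with markings. If $C\to A$ has degree $D$, then $\operatorname{vol}C=D\operatorname{vol}A$ and $\rho(C)=\rho(A)$, where*
$$\rho(A)=\inf\{t:\ \mathbf 1\le Aq\le t\mathbf 1\text{ for some }q\ge0\}.$$

*Proof.* Coverings compose, by multiplying weights. Let $B\to A$ and $C\to A$ have weights $b$ and $d$. On the pairs $(x,y)$ with the same image in $V$, define
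$$P_{(x,y),(x',y')}=B_{xx'}C_{yy'}/A_{vv'},$$
where $v,v'$ are the images and $0/0=0$. By (1), $P$ covers $B$ with weights $d_y$ and covers $C$ with weights $b_x$. In the marked case, mark $(x,y)$ by $\kappa_v/(b_xd_y)$. This proves transitivity.

Given $q\ge 0$ on $V$, put $\tilde q_x=d_xq_{\pi(x)}$. Then $C\tilde q=(Aq)\circ\pi$ and $\sum\tilde q=D\sum q$. Applying this to the two formulas for the volume gives $\operatorname{vol}C=D\operatorname{vol}A$. It also gives $\rho(C)\le\rho(A)$.

Conversely, given $\tilde q\ge0$ on $W$, put $q_w=D^{-1}\sum_{y\in\pi^{-1}(w)}\tilde q_y$. By (1) and symmetry,
$$(Aq)_v=D^{-1}\sum_{x\in\pi^{-1}(v)}d_x(C\tilde q)_x.$$
This is an average of entries of $C\tilde q$, so $\rho(A)\le\rho(C)$. ∎

Now let $A,A'$ be connected rational weighted graphs on $V,V'$. For $\alpha,\beta\in V\times V'$, introduce unknown column vectors $u_\alpha\in\mathbb R^2$ and unknown $2\times2$ matrices $X_{\alpha\beta}$. For $\alpha=(v,v')$ and all $\beta,w,w'$, impose
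$$X_{\beta\alpha}=X_{\alpha\beta}^{\mathsf T},\qquad
\sum_{w'}X_{\alpha,(w,w')}\binom10=A_{vw}u_\alpha,\qquad
\sum_{w}X_{\alpha,(w,w')}\binom01=A'_{v'w'}u_\alpha.\tag{S}$$
A solution is *admissible* if each $X_{\alpha\beta}$ is zero or has four positive entries, and some $X_{\alpha\beta}$ is nonzero.

Given markings with values in $\mathbb Q\cup\{\infty\}$, define subspaces of $\mathbb R^2$ by
$$U_{(v,v')}=\begin{cases}\mathbb R^2&\text{if }\kappa_v=\kappa_{v'}\in\{0,\infty\},\\ \mathbb R(\kappa_v,\kappa_{v'})^{\mathsf T}&\text{if both are finite and }\kappa_v\kappa_{v'}>0,\\ 0&\text{otherwise.}\end{cases}$$
A positive vector $(d,d')^{\mathsf T}$ lies in $U_{(v,v')}$ exactly when $\kappa_v/d=\kappa_{v'}/d'$. In the marked case we add to (S) the condition that the columns of $X_{\alpha\beta}$ lie in $U_\alpha$. In the unmarked case we put $U_\alpha=\mathbb R^2$.

**Proposition 2.3.** *In both the marked and the unmarked case, the following are equivalent and decidable in polynomial time.*

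1. *$A$ and $A'$ have a common covering.*
2. *(S) has an admissible solution.*
3. *$A$ and $A'$ have a connected common covering with rational entries and weights, on at most $2|V||V'|$ vertices.*

*Moreover, each admissible solution yields a common covering, possibly disconnected, of degree $\sum_{v'}u^1_{(v,v')}$ over $A$ and degree $\sum_vu^2_{(v,v')}$ over $A'$.*

*Proof.* Let $C$ be a common covering, with maps $\pi,\pi'$ and weights $d,d'$. Write $x\in\alpha$ if $(\pi x,\pi'x)=\alpha$, and put $\delta_x=(d_x,d'_x)^{\mathsf T}$. Then
$$u_\alpha=\sum_{x\in\alpha}\delta_x,\qquad X_{\alpha\beta}=\sum_{x\in\alpha,\,y\in\beta}C_{xy}\,\delta_x\delta_y^{\mathsf T}\tag{2}$$
is an admissible solution.

Conversely, take an admissible solution. By (S), for each $\alpha$ either $u_\alpha$ and all $X_{\alpha\beta}$ vanish, or $u_\alpha$ is a positive vector of $U_\alpha$. Discard the $\alpha$ of the first kind. For each remaining $\alpha$ choose a basis $(\xi_x)_{x\in\alpha}$ of $U_\alpha$:

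- if $\dim U_\alpha=1$, take $u_\alpha$;
- if $\dim U_\alpha=2$, take $(1,\varepsilon)^{\mathsf T}$ and $(\varepsilon,1)^{\mathsf T}$.

Let $W$ be the disjoint union of these index sets, with its evident maps $\pi,\pi'$. The columns of $X_{\alpha\beta}$ lie in $U_\alpha$ and its rows lie in $U_\beta$. So there are unique expansions
$$u_\alpha=\sum_{x\in\alpha}m_x\xi_x,\qquad X_{\alpha\beta}=\sum_{x\in\alpha,\,y\in\beta}m_{xy}\xi_x\xi_y^{\mathsf T},$$
and $m_{xy}=m_{yx}$. For $\varepsilon=0$, all $m_x$ and all coefficients of the nonzero $X_{\alpha\beta}$ are positive. This persists for a small rational $\varepsilon>0$, which we fix.

Put $\delta_x=(d_x,d'_x)^{\mathsf T}=m_x\xi_x$ and $C_{xy}=m_{xy}/(m_xm_y)$. Then (2) holds, and the second equation of (S) reads
$$\sum_{x\in\alpha}\Big(\sum_{y\in\pi^{-1}(w)}C_{xy}d_y-A_{vw}\Big)\delta_x=0.$$
The vectors $\delta_x$, $x\in\alpha$, are linearly independent, so (1) holds. The same argument applies to $A'$. The markings agree because $\delta_x\in U_\alpha$. The degrees are read off from (2).

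The admissible solutions with a given set of zero blocks form a relatively open subset of a subspace defined over $\mathbb Q$. So if there is an admissible solution, there is a rational one. It gives a rational $C$, and any connected component of $C$ is as in condition 3.

To decide condition 2, start with the cone of nonnegative solutions of (S). Use linear programming to find the entries that vanish on the whole cone. Set to zero each block $X_{\alpha\beta}$ containing such an entry, and repeat. This stabilises after at most $|V|^2|V'|^2$ rounds and loses no admissible solution. If the final cone is nonzero, every point of its relative interior is admissible. ∎

## 3. Realising a common covering

Call a graph manifold *simple* if:

- each piece is $\Sigma_v\times S^1$, with $\Sigma_v$ orientable of genus at least 2;
- the dual graph has no loops;
- the fibres are oriented so that every $p_e$ equals $1$.

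Every graph manifold has a finite cover with the first property and all $p_e=\pm1$ [KL, Lemma 2.1]. Pull back the mod 2 homology cover of its dual graph. This removes the loops and kills the class of $(p_e)$ in $H^1(\,\cdot\,;\{\pm1\})$. After reorienting fibres, we obtain a simple finite cover.

In a simple manifold the charges are integers, and $A_{vw}=n_{vw}/(\chi_v\chi_w)$, where $n_{vw}$ is the number of edges from $v$ to $w$.

We use the following fact [N2, Lemma 3.2]. *Let $\Sigma$ be a compact orientable surface of positive genus, and prescribe a partition of $h$ for each boundary circle. A connected cover of degree $h$ with these boundary degrees exists if the total number of parts is congruent to $h\chi(\Sigma)$ modulo 2.*

**Proposition 3.1.** *Let $M,N$ be simple. If $A(M)$ and $A(N)$ have a common covering, then $M$ and $N$ have simple finite covers with isomorphic dual graphs and with all $\chi_x$ equal to one number $\ell$. If they have a common marked covering, these covers can be chosen homeomorphic.*

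*Proof.* Take a connected rational common covering $C$ on $W$. Replacing $(C,d,d')$ by $(C/t,td,td')$, assume that the weights are integers. For $x\in W$ write $v=\pi x$, $v'=\pi'x$ and $f_x=d_x\chi_v$. Let $b_v$ be the number of components of $\partial M$ in $M_v$, and define $b_{v'}$ likewise for $N$.

Let $\ell$ be a sufficiently divisible positive integer, and put $h_x=\ell/\chi_v$. All the divisibility and evenness conditions below can then be met at once.

*The graph.* Let $\Theta$ be the graph on $W$ with $\ell C_{xy}$ edges between $x$ and $y$. By (1), $C_{xy}>0$ implies $n_{vw}>0$, where $w=\pi y$. In particular $\Theta$ has no loops. Map $\Theta$ to the dual graph of $M$ by distributing the edges between $x$ and $y$ evenly among those between $v$ and $w$. For each $e:v\to w$ and each $x$ over $v$,
$$\sum_{\tilde e:x\to y\text{ over }e}f_y=\frac{\ell\chi_w}{n_{vw}}\sum_{y\in\pi^{-1}(w)}C_{xy}d_y=h_x.$$

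*The pieces.* There is therefore a connected cover $\Sigma_x\to\Sigma_v$ of degree $h_x$ with the following boundary circles:

- for each $\tilde e:x\to y$ over $e$, one circle of degree $f_y$ over the circle of $e$;
- over each of the other $b_v$ circles, $2\max(1,b_{v'})$ circles of equal degree.

The parity condition holds because $\ell$ and all $\ell C_{xy}$ are even.

In $\Sigma_x\times S^1$, the torus of $\tilde e$ has a basis consisting of the fibre $z_v$ and a lift $\sigma_{\tilde e}$ of $s_e^{f_y}$. If $b_v>0$, the fibre and the classes $\sigma_{\tilde e}$ are part of a basis of $H_1(\Sigma_x\times S^1;\mathbb Z)$. If $b_v=0$, they generate a direct summand with the single relation $\sum\sigma_{\tilde e}=h_xk_vz_v$. As $f_x$ divides $h_x$, in both cases some homomorphism to $\mathbb Z/f_x$ sends $z_v$ to $1$ and every $\sigma_{\tilde e}$ to $0$.

Let $\tilde M_x$ be the corresponding cover. It is an oriented circle bundle over $\Sigma_x$, hence a product, and it has degree $h_xf_x=\ell d_x$ over $M_v$. Its torus $\tilde e$ covers the torus $e$ with subgroup $\langle z_v^{f_x},z_w^{f_y}\rangle$.

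This subgroup is symmetric in $x$ and $y$. So the pieces glue along $\Theta$ to a connected finite cover $\tilde M$ of $M$. It is simple, with $\chi_x=\ell$. Construct $\tilde N$ in the same way, with the same $\Theta$ and $\ell$.

*The marked case.* By Lemma 2.1, the markings of $\tilde M_x$ and $\tilde N_x$ are $\kappa_v/(\ell d_x)$ and $\kappa_{v'}/(\ell d'_x)$, which are equal. In particular $b_v$ and $b_{v'}$ are both zero or both positive, so both pieces have $2b_vb_{v'}$ unglued tori. Their bases have the same Euler characteristic and the same number of boundary circles. Choose a product homeomorphism $\tilde M_x\to\tilde N_x$ preserving the orientation, the oriented fibre and the edge labels.

It sends $s_{\tilde e}$ to $s'_{\tilde e}+m_{\tilde e}z'_x$ for some integers $m_{\tilde e}$. If $b_v=0$, equality of the charges gives $\sum m_{\tilde e}=0$. So in either case there is a map $\psi$ from the base to $S^1$ of degree $-m_{\tilde e}$ along the projection of each $s'_{\tilde e}$. Composing with $(q,\zeta)\mapsto(q,\psi(q)\zeta)$ makes all $m_{\tilde e}$ zero.

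On each JSJ torus, the homeomorphisms from the two sides now agree on the homology basis formed by the two fibres. They are thus isotopic there, and glue to a homeomorphism $\tilde M\to\tilde N$. ∎

## 4. Measure equivalence forgets the markings

The next lemma is a variant of Gaboriau's theorem that a commutator is a measure free factor [Ga2]. The use of planar duality follows [BLPS, CGMT].

**Lemma 4.1.** *Let $z,r$ be commuting elements of a countable group $K$. Then*
$$G_1=\langle K,a,b\mid [a,z]=[b,z]=1,\ [a,b]=r\rangle\quad\text{and}\quad G_2=\langle K,t\mid[t,z]=1\rangle$$
*are measure equivalent.*

*Proof.* The planar dual of the uniform spanning tree of $\mathbb Z^2$ is almost surely a one-ended tree [Pe, BLPS]. Taking a product with a Bernoulli shift, we get a free probability-preserving action of $\mathbb Z^2$ on a space $B$, with a Borel choice of such a spanning tree $\tau$ in the grid on each orbit. By [OW], a single transformation has the same orbits, after discarding a null set.

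Let $a,b$ act on $B$ by the generators of $\mathbb Z^2$, let $t$ act by this transformation, and let $K$ act trivially. This defines actions of $G_1$ and $G_2$.

Fix an orbit $O$. The action groupoid $G_1\ltimes O$ is generated by a copy $K_x$ of $K$ at each $x\in O$ and by the edges of the grid. Its defining relations are:

- (i) each edge from $x$ to $x'$ conjugates $z_x$ to $z_{x'}$;
- (ii) the boundary of each square, read from the appropriate corner $x$, equals $r_x$.

For a square $Q$, let $\epsilon(Q)$ be the first side crossed by the ray from $Q$ in the dual tree. Then $\epsilon$ is a bijection from the squares to the edges outside $\tau$. Every other side of $Q$ lies in $\tau$ or is $\epsilon(Q')$ for a child $Q'$ of $Q$. Each square has finitely many descendants, since the dual tree is one-ended.

By induction on the number of descendants, the relations (ii) amount to definitions of the edges $\epsilon(Q)$ as words in the edges of $\tau$ and the loops $r_x$. Eliminate these generators and relations. Relation (i) for an eliminated edge follows from (i) for the edges of $\tau$, because $r$ commutes with $z$.

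The free groupoid on the tree $\tau$ is $O\times O$. So $G_1\ltimes O$ is generated by the groups $K_x$ and the groupoid $O\times O$, subject only to the requirement that the arrow from $x$ to $x'$ conjugates $z_x$ to $z_{x'}$. The groupoid $G_2\ltimes O$ has the same description, using the line traced by $t$ in place of $\tau$.

We obtain an isomorphism $G_1\ltimes B\to G_2\ltimes B$ which is the identity on $B$. It is Borel, since each arrow is rewritten by a finite procedure. It has the form $(g,x)\mapsto(c(g,x),x)$, where $c$ is a cocycle and each $c(\cdot,x)$ is a bijection. Then $B\times G_2$, with
$$(g,h)(x,k)=(gx,c(g,x)kh^{-1}),$$
is a coupling: $B\times\{1\}$ is a fundamental domain for both groups. ∎

**Proposition 4.2.** *For a simple graph manifold $M$, the measure equivalence class of $\pi_1M$ depends only on the dual graph and the numbers $\chi_v$.*

*Proof.* Define a model graph of groups on the dual graph. The group at $v$ is $\langle z_v\rangle\times F$, where $F$ is free of rank $1+\chi_v$, with a basis containing one letter $s_e$ for each edge from $v$. An edge $e:v\to w$ identifies $(z_v,s_e)$ with $(s_{\bar e},z_w)$.

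The JSJ splitting of $\pi_1M$ has the same edge identifications. It also has the model vertex group at each piece meeting $\partial M$. At any other piece, of genus $g$, the vertex group is generated by a central element $z_v$ and elements $a_i,b_i,s_e$, with the relation
$$\prod_{i=1}^g[a_i,b_i]\prod_es_e=z_v^{k_v}.$$
In the resulting presentation of $\pi_1M$, the letters $a_1,b_1$ occur only in this relation and in $[a_1,z_v]=[b_1,z_v]=1$. By Lemma 4.1 we may replace them by one letter $t$ commuting with $z_v$, and drop the displayed relation, without changing the measure equivalence class.

The new vertex group is $\langle z_v\rangle\times F$, with $F$ free on $t$, the $s_e$, and the $a_i,b_i$ for $i\ge2$. Its rank is $2g-1+\deg v=1+\chi_v$. Doing this at each such vertex in turn gives the model group. ∎

## 5. Couplings preserve the pieces and their centres

This section is the analogue of the recognition step of [HHI]. We use the formalism of Sako [Sa2]. Statements about measurable sets hold up to null sets.

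A *measure embedding* $\Omega$ of $P$ into $\Lambda$ is defined like a coupling, except that $|\Omega|_P$ may be infinite. For $R\le P$ and $Q\le\Lambda$, let $E(R,Q)$ be the essential union of all $R\times Q$-invariant sets $S\subseteq\Omega$ with $|S|_Q<\infty$. This set is decreasing in $R$ and increasing in $Q$, and
$$(g,h)E(R,Q)=E(gRg^{-1},hQh^{-1}).$$
For a coupling, $E(Q,R)$ is defined symmetrically.

We will often use the following observation. Suppose an $R$-invariant, $\Lambda$-equivariant map takes values in a countable $\Lambda$-set. Then its fibre over a point $y$ has $\Lambda_y$-covolume at most $|\Omega|_\Lambda$, and so lies in $E(R,\Lambda_y)$.

**Lemma 5.1.**

- (a) *$E(R,Q_1)\cap E(R,Q_2)=E(R,Q_1\cap Q_2)$.*
- (b) *If $Q_1,\dots,Q_n$ are amenable and $L^\infty(\bigsqcup_i\Omega/Q_i)$ has an $R$-invariant mean, then $R$ is amenable.*
- (c) *$E(R,Q)$ is null if $R$ is infinite and $Q$ is trivial, or if $R$ is nonamenable and $Q$ is amenable.*
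- (d) *In a coupling, if $E(R,Q)\cap E(Q,R_1)$ is not null, then $[R:R\cap R_1]<\infty$.*

*Proof.* (a) For an $R\times Q$-invariant set $S$, let $n_{S,Q}(\omega)$ count the cosets $Qh\subseteq\Lambda$ with $h\omega\in S$. This function is $R\times\Lambda$-invariant, and its integral over $\Omega/\Lambda$ is $|S|_Q$. Suppose $S_i$ is $R\times Q_i$-invariant with $|S_i|_{Q_i}<\infty$. Then
$$n_{S_1\cap S_2,\,Q_1\cap Q_2}\le n_{S_1,Q_1}\,n_{S_2,Q_2}<\infty$$
almost everywhere. The sublevel sets of the left side exhaust $S_1\cap S_2$ by invariant sets of finite $(Q_1\cap Q_2)$-covolume. The other inclusion is monotonicity.

(b) A fundamental domain for $P$ gives a unital positive $P$-map $\ell^\infty(P)\to L^\infty(\Omega)$. Averaging over $Q_i$ gives a unital positive $P$-map $L^\infty(\Omega)\to L^\infty(\Omega/Q_i)$. So $\ell^\infty(P)$ has an $R$-invariant mean.

(c) An infinite group with a fundamental domain preserves no set of finite positive measure. The second assertion follows from (b).

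(d) Choose sets $S,S_1$ as in the definitions of $E(R,Q)$ and $E(Q,R_1)$, with $S\cap S_1$ not null. The sets $S\cap gS_1$, for $g\in R/(R\cap R_1)$, have equal positive measure in the finite measure space $S/Q$. Almost every point lies in only finitely many of them, since $n_{S_1,R_1}<\infty$. Hence there are only finitely many cosets. ∎

The next argument goes back to Adams [Ad].

**Lemma 5.2.** *Let $\Omega$ be a measure embedding of a nonamenable group $P$ into $\Lambda$, and let $Z\le P$ be central. Suppose $\Lambda$ acts on a countable tree $\mathcal T$ without inversions, with finitely many edge orbits and amenable edge stabilisers. Then the sets $E(Z,\Lambda_y)$, $y\in V(\mathcal T)$, cover $\Omega$.*

*Proof.* Orient the edges invariantly. A nonempty bounded set of vertices has a circumcentre, which is a vertex or the midpoint of an edge. In the second case pass to the origin of that edge. Call the resulting vertex the *centre* of the set.

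Let $\Omega_0$ be the complement of the union. It is $P\times\Lambda$-invariant; suppose it is not null. Call a measurable map on a $Z\times\Lambda$-invariant subset of $\Omega_0$ *natural* if it is $Z$-invariant and $\Lambda$-equivariant. No non-null set carries a natural map to $V(\mathcal T)$. Nor does one carry a natural map to $\operatorname{Prob}(V(\mathcal T))$, since we could take the centre of the atoms of maximal mass.

The space $\overline{\mathcal T}=V(\mathcal T)\cup\partial\mathcal T$, with the topology generated by half-trees, is compact and metrisable. The $\Lambda$-equivariant maps $\Omega_0\to\operatorname{Prob}(\overline{\mathcal T})$ form a nonempty weak* compact convex set. The amenable group $Z$ fixes a point of this set, which is a natural map $\mu$.

For every such $\mu$, almost every $\mu_\omega$ vanishes on $V(\mathcal T)$. Also $\mu_\omega^{\otimes3}$ vanishes on triples of distinct ends, because these have a median vertex. So $\mu_\omega$ is supported on one or two ends.

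Countable convex combinations of natural maps are natural. We may therefore choose $\mu$ maximising $\int_{\Omega_0/\Lambda}|\operatorname{supp}\mu_\omega|$. Comparing $\mu$ with $\frac12(\mu+\mu\circ g)$, for $g\in P$, shows that $\xi(\omega)=\operatorname{supp}\mu_\omega$ is $P$-invariant.

Using a fundamental domain, choose a $\Lambda$-equivariant map $o:\Omega_0\to V(\mathcal T)$. Let $\nu_n(\omega)$ be the average, over $\eta\in\xi(\omega)$, of the uniform measure on the first $n$ edges of the ray $[o(\omega),\eta)$. Rays to the same end eventually merge, so
$$\|\nu_n(g\omega)-\nu_n(\omega)\|_1\to0\qquad(g\in P).$$
The $\nu_n$ are $\Lambda$-equivariant. They define densities of mass $|\Omega_0|_\Lambda$ on $\bigsqcup_e\Omega_0/\Lambda_e$, where $e$ runs over representatives of the edge orbits. By dominated convergence, these densities are asymptotically $P$-invariant in $L^1$. A limit is a $P$-invariant mean, contradicting Lemma 5.1(b). ∎

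For Theorem C we also allow hyperbolic pieces. Let $N$ be irreducible with nontrivial JSJ decomposition, and suppose each Seifert piece is a product $\Sigma\times S^1$ with $\chi(\Sigma)<0$. Let $H=\pi_1N$ act on its JSJ tree $T'$. Let $Z_{v'}$ be the centre of the vertex stabiliser $H_{v'}$, which is trivial for a hyperbolic piece.

Edge stabilisers are abelian. A segment of length 2 with midpoint $v'$ has pointwise stabiliser $Z_{v'}$, and adjacent centres meet trivially. So segments of length 3 have trivial pointwise stabiliser. Since $Z_{v'}$ fixes all neighbours of $v'$, it follows that
$$Z_{v'}\cap H_{w'}\ne1\ \Longrightarrow\ d(v',w')\le1.\tag{3}$$

Hyperbolic pieces are handled by the following consequence of [Sa1, Theorem 3.1].

> (∗) A nonamenable group with infinite centre has no measure embedding into a lattice of $\mathrm{PSL}_2(\mathbb C)$.

Indeed, that theorem says that Ozawa's class $\mathcal S$ passes to measurably embedded groups. The class contains all hyperbolic groups, hence all these lattices, and it contains no nonamenable group with infinite centre.

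**Lemma 5.3.** *Let $P$ be nonamenable with an infinite central subgroup $Z$, and let $\Omega$ be a measure embedding of $P$ into $H$. The sets $E(P,H_{v'})$, for Seifert vertices $v'$ of $T'$, partition $\Omega$. Each has finite $H_{v'}$-covolume and is contained in $E(Z,Z_{v'})$.*

*Proof.* For almost every $\omega$, the set $\{v':\omega\in E(Z,H_{v'})\}$ is nonempty, by Lemma 5.2. It has diameter at most 2, by Lemma 5.1(a) and (c). Its centre defines a $P$-invariant, $H$-equivariant map $\Omega\to V(T')$.

The fibre over $v'$ lies in $E(P,H_{v'})$. These latter sets are pairwise disjoint by Lemma 5.1(a) and (c), because distinct vertex stabilisers have abelian intersection. So they are exactly the fibres.

Each non-null fibre is a measure embedding of $P$ into $H_{v'}$. By (∗), $v'$ is then a Seifert vertex. Now apply Lemma 5.2 to this fibre and the action of $H_{v'}$ on a Cayley tree of the free group $H_{v'}/Z_{v'}$. All stabilisers of that action equal $Z_{v'}$. ∎

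**Proposition 5.4.** *Let $M,N$ be simple, with groups $G,H$ and JSJ trees $T,T'$, and let $\Omega$ be a coupling. For vertices $v$ of $T$ and $v'$ of $T'$,*
$$\Omega_{(v,v')}:=E(G_v,H_{v'})=E(H_{v'},G_v)\subseteq E(Z_v,Z_{v'})\cap E(Z_{v'},Z_v).$$
*For almost every $\omega$, the relation $\omega\in\Omega_{(v,v')}$ is the graph of an isomorphism $T\to T'$.*

*Proof.* Lemma 5.3 applies to every $G_v$ and, with the roles exchanged, to every $H_{v'}$. If $E(G_v,H_{v'})\cap E(H_{v'},G_w)$ is not null, then $G_v\cap G_w$ has finite index in $G_v$ by Lemma 5.1(d), so $w=v$. The sets $E(H_{v'},G_w)$ cover $\Omega$ as $w$ varies. Hence $E(G_v,H_{v'})\subseteq E(H_{v'},G_v)$, and equality holds by symmetry. Lemma 5.3 now gives the displayed inclusion and shows that the relation is a bijection.

If $v,w$ are adjacent, then $Z_v\le G_w$, so
$$\Omega_{(v,v')}\cap\Omega_{(w,w')}\subseteq E(Z_{v'},Z_v)\cap E(Z_v,H_{w'}).$$
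If the left side is not null, Lemma 5.1(d) and (3) give $d(v',w')\le1$. So the bijection preserves adjacency, and by symmetry so does its inverse. ∎

## 6. Comparing adjacent centres

Keep the setting of Proposition 5.4. For a pair $\alpha=(v,v')$ of tree vertices, put
$$Z^1_\alpha=Z_{v'},\quad Z^2_\alpha=Z_v,\qquad\chi^1_\alpha=\chi_v,\quad\chi^2_\alpha=\chi_{v'}.$$
The indices are crossed on purpose: when $H\le G$ and $\Omega=G$, covolumes of subgroups of $H$ measure degrees over $M$.

Let $\mathcal I_\alpha$ be the $\sigma$-algebra of $Z_v\times Z_{v'}$-invariant subsets of $\Omega_\alpha$. The free groups $F_v=G_v/Z_v$ and $F_{v'}=H_{v'}/Z_{v'}$ act on it. It carries two $F_v\times F_{v'}$-invariant measures
$$m^i_\alpha(S)=|S|_{Z^i_\alpha},\qquad i=1,2.$$
They have the same null sets, and both are $\sigma$-finite by Proposition 5.4.

We use Gaboriau's proportionality theorem [Ga1]: *a coupling $\Omega'$ of groups $\Gamma,\Gamma'$ satisfies $b_1^{(2)}(\Gamma)/|\Omega'|_\Gamma=b_1^{(2)}(\Gamma')/|\Omega'|_{\Gamma'}$.* Note that $b_1^{(2)}(F_v)=\chi_v$.

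**Lemma 6.1.** *The groups $F_v$ and $F_{v'}$ have fundamental domains $D,D'\in\mathcal I_\alpha$. For $i=1,2$,*
$$t^i_\alpha:=m^i_\alpha(D)/\chi_v=m^i_\alpha(D')/\chi_{v'}<\infty.$$

*Proof.* Let $S\in\mathcal I_\alpha$ have $m^2_\alpha(S)<\infty$, and put $\Phi(\omega)=\{g\in F_v:\omega\in gS\}$. This map is $\mathcal I_\alpha$-measurable and equivariant. The integral of $|\Phi|$ over $\Omega_\alpha/G_v$ is $m^2_\alpha(S)$, so $\Phi(\omega)$ is finite almost everywhere.

The torsion-free group $F_v$ acts freely on its nonempty finite subsets. The preimage under $\Phi$ of a set of orbit representatives is therefore a fundamental domain for $F_v$ on $F_vS$. Exhausting $\Omega_\alpha$ by such sets gives $D$, and $D'$ is obtained symmetrically. We have
$$m^2_\alpha(D)=|\Omega_\alpha|_{G_v}<\infty,\qquad m^1_\alpha(D')=|\Omega_\alpha|_{H_{v'}}<\infty.\tag{4}$$

The derivative $\lambda=dm^2_\alpha/dm^1_\alpha$ is $F_v\times F_{v'}$-invariant. On $\{1/n\le\lambda\le n\}$, both domains have finite measure for both measures. So, if this set is not null, a point realisation of $\mathcal I_\alpha$ on it is a coupling of $F_v$ and $F_{v'}$ for either measure. Apply Gaboriau's theorem and let $n\to\infty$. This proves the equality, and (4) shows that one side is finite. ∎

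**Proposition 6.2.** *The system (S) for $A(M)$ and $A(N)$ has an admissible solution with $\sum_{v'}u^1_{(v,v')}=|\Omega|_H$ and $\sum_vu^2_{(v,v')}=|\Omega|_G$.*

*Proof.* Let $e:v\to w$ and $e':v'\to w'$ be edges of $T$ and $T'$. Put $\alpha=(v,v')$, $\beta=(w,w')$ and $\Omega_{ee'}=\Omega_\alpha\cap\Omega_\beta$. This set is invariant under
$$G_e\times H_{e'}=Z_v\times Z_w\times Z_{v'}\times Z_{w'}.$$
In particular it belongs to $\mathcal I_\alpha$.

The adjacent centres $Z^1_\beta=Z_{w'}$ and $Z^2_\beta=Z_w$ inject into $F_{v'}$ and $F_v$ respectively. By Lemma 6.1, $Z^j_\beta$ has a fundamental domain $\Delta^j_{ee'}\in\mathcal I_\alpha$ on $\Omega_{ee'}$. A fundamental domain for $Z^i_\alpha$ on $\Delta^j_{ee'}$ is then one for $Z^i_\alpha\times Z^j_\beta$ on $\Omega_{ee'}$. Hence
$$Y^{ij}_{ee'}:=m^i_\alpha(\Delta^j_{ee'})=|\Omega_{ee'}|_{Z^i_\alpha\times Z^j_\beta}.$$
The last expression treats the two ends of the edges alike. Computing it from the other end gives
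$$Y^{ij}_{ee'}=Y^{ji}_{\bar e\bar e'}.\tag{5}$$
These four numbers vanish if $\Omega_{ee'}$ is null, and are all positive otherwise. Like the $t^i_\alpha$, they depend only on the images of the edges and vertices in the dual graphs.

Fix $\alpha$ and $e$. By Proposition 5.4, $\Omega_\alpha$ is the disjoint union of the sets $\Omega_{ee'}$, over the edges $e'$ of $T'$ from $v'$. The group $F_{v'}$ permutes these edges, and the stabiliser of $e'$ is the image of $Z_{w'}$. So the union of the $\Delta^1_{ee'}$, over orbit representatives $e'$, is a fundamental domain for $F_{v'}$. The same argument applies with $G$ and $H$ exchanged. In terms of the dual graphs, we obtain
$$\sum_{e'\text{ from }v'}Y^{i1}_{ee'}=\chi_{v'}t^i_\alpha,\qquad\sum_{e\text{ from }v}Y^{i2}_{ee'}=\chi_vt^i_\alpha.\tag{6}$$
The first identity holds for every $e$ from $v$, and the second for every $e'$ from $v'$. In particular all $Y^{ij}_{ee'}$ are finite.

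For pairs $\alpha=(v,v')$ and $\beta=(w,w')$ of vertices of the dual graphs, set
$$X^{ij}_{\alpha\beta}=\frac1{\chi^i_\alpha\chi^j_\beta}\sum_{e:v\to w}\ \sum_{e':v'\to w'}Y^{ij}_{ee'},\qquad u^i_\alpha=\frac{\chi_v\chi_{v'}}{\chi^i_\alpha}\,t^i_\alpha.$$
Equation (5) gives the first equation of (S). By (6),
$$\sum_{w'}X^{i1}_{\alpha,(w,w')}=\frac{n_{vw}\chi_{v'}t^i_\alpha}{\chi^i_\alpha\chi_w}=A_{vw}u^i_\alpha,$$
and the third equation follows in the same way. Each block is zero or positive, and some $\Omega_{ee'}$ is not null. So the solution is admissible.

Finally, (4) gives $u^1_\alpha=|\Omega_\alpha|_{H_{v'}}$ and $u^2_\alpha=|\Omega_\alpha|_{G_v}$. For fixed $v\in V(T)$, the sets $\Omega_{(v,v')}$ partition $\Omega$ and are permuted by $H$ like the vertices of $T'$. Summing over orbit representatives gives $\sum_{v'}u^1_{(v,v')}=|\Omega|_H$. The other sum is symmetric. ∎

## 7. Proofs of the main results

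**Theorem A.** By Lemmas 2.1 and 2.2, passing to finite covers preserves both sides of the equivalence. It also multiplies the two sides of the volume formula by the same factor. So assume that $M,N$ are simple.

A common covering implies measure equivalence by Propositions 3.1 and 4.2. Conversely, let $\Omega$ be a coupling. Propositions 6.2 and 2.3 give a common covering $C$, of degree $|\Omega|_H$ over $A(M)$ and degree $|\Omega|_G$ over $A(N)$. By Lemma 2.2,
$$|\Omega|_H\operatorname{vol}A(M)=\operatorname{vol}C=|\Omega|_G\operatorname{vol}A(N).\qquad∎$$

**Theorem B.** Given a common finite cover, orient it and $N$ so that both covering maps preserve orientation, and apply Lemma 2.1. Conversely, given a common marked covering, pass to simple covers using Lemmas 2.1 and 2.2, and apply Proposition 3.1. ∎

**Theorem C.** Let $\Omega$ be a coupling of $G=\pi_1M$, with $M$ simple, and $H=\pi_1N$. Then $H$ is nonamenable, and $b_1^{(2)}(H)=0$ by [LL, Ga1]. So $H$ is neither cyclic nor a nontrivial free product. By geometrisation, $N$ is irreducible with incompressible boundary. It is not covered by a torus bundle, since $H$ is nonamenable. It is not hyperbolic, by (∗) applied to $G_v$.

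Suppose $N$ is Seifert fibred. After passing to a finite cover, $H$ has infinite centre. By Lemma 5.3, some $E(H,G_v)$ is not null. Since $E(G,H)=\Omega$, Lemma 5.1(d) gives $[G:G_v]<\infty$, which is false.

So, after passing to a finite cover, $N$ is as in Lemma 5.3. For almost every $\omega$ define $\theta_\omega:V(T)\to V(T')$ by the condition $\omega\in E(G_v,H_{\theta_\omega(v)})$. Its values are Seifert vertices. For adjacent $v,w$, Lemmas 5.3 and 5.1(a) give
$$E(G_v,H_{v'})\cap E(G_w,H_{w'})\subseteq E(Z_v,Z_{v'}\cap H_{w'}).$$
By Lemma 5.1(c) and (3), $\theta_\omega$ sends adjacent vertices to equal or adjacent vertices. Its image thus lies in one component $\Xi(\omega)$ of the subforest spanned by the Seifert vertices.

The map $\Xi$ is $G$-invariant and $H$-equivariant. So $E(G,H_{\Xi_0})$ is not null for some component $\Xi_0$. By Lemma 5.1(d), $H_{\Xi_0}$ has finite index in $H$. A finite-index subgroup of $H$ acts minimally on $T'$, so $\Xi_0=T'$. Hence $N$ has no hyperbolic piece. ∎

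**Corollary D.** (1) Given a tree, take for each non-leaf $v$ the product of a circle and a planar surface with $\deg v+1$ boundary circles. Glue the pieces of adjacent non-leaves by exchanging the fibre and the base circle. By van Kampen's theorem, the fundamental group of this regular graph manifold is the RAAG of the tree. Its nonzero matrix entries are
$$A_{vw}=\frac1{(\deg v-1)(\deg w-1)},\qquad v,w\text{ adjacent non-leaves}.$$
Every piece meets the boundary, so all markings are $\infty$ and every common covering is marked. By Theorems A and B, measure equivalence implies commensurability. The converse holds for all countable groups. Decidability is Proposition 2.3.

(2) For $1\le g\le h$, take the products of a circle with surfaces of genus $g$ and $h$, each with four boundary circles. Glue each piece to itself along one pair of tori, and join the pieces along the two remaining pairs, always with $|p_e|=1$. The resulting closed graph manifold has $A_{vw}=2/(\chi_v\chi_w)$ for all $v,w$, with $\chi_1=2g+2$ and $\chi_2=2h+2$.

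Every vector $Aq$ is proportional to $(1/\chi_1,1/\chi_2)$, so $\rho(A)=(h+1)/(g+1)$. By Theorem A and Lemma 2.2, this ratio is a measure equivalence invariant.

(3) An element $t$ of the fundamental group of the orbit relation gives a self-coupling with covolume ratio $t^{\pm1}$ [Fu]. Restrict both actions to the group of the same regular finite cover. This does not change the ratio, so Theorem A gives $t=1$. ∎
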